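\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\bq}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Dd}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\jx}{\langle\xi\rangle}
\DeclareMathOperator{\dv}{div}

\title[Large solitary waves on a vertical fibre]{On large solitary waves of the free boundary Navier-Stokes equations on a vertical fibre}
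\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a viscous incompressible film falling down a vertical cylindrical fibre under gravity and surface tension, with no other forcing. For small Bond number $B$, we construct axisymmetric solitary waves of any prescribed amplitude for the free boundary Stokes and Navier-Stokes equations. These waves are close to static beads, ride on a film of thickness of order $B$, and have speed of order $B^{3/2}$. We also prove that the critical thickness $\Lambda_*B$, $\Lambda_*\approx1.68$, predicted formally by Kalliadasis and Chang, is sharp. Thicker films carry beads whose size is comparable to the fibre radius. On thinner films, every slow solitary wave obeying scale-invariant bounds has amplitude at most a multiple of the film thickness. The proofs combine an estimate of the normal stress that is uniform in the depth with a monotone formulation of the Landau-Levich-Bretherton equation.
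\end{abstract}

\keywords{solitary waves, free boundary, Navier-Stokes equations, fibre coating, critical thickness}
\subjclass[2020]{35R35, 35Q30, 35C07, 76A20, 76D45}
\maketitle
\tableofcontents

\section{Introduction}
This paper deals with solitary waves on a viscous film that runs down a vertical fibre. Such a film tends to collect into beads, which slide over a much thinner coating \cite{Quere,KDB}. Qu\'er\'e \cite{Quere} observed that beads form only if the coating is thicker than a critical value proportional to $R_0^3/\ell_c^2$, where $R_0$ is the radius of the fibre and $\ell_c$ is the capillary length. Kalliadasis and Chang \cite{KC} explained this within Frenkel's thin film equation \cite{Frenkel}. By formal matched asymptotics and numerics, they found that the amplitude and the speed of its solitary waves diverge as the thickness approaches $1.68\,R_0^3/\ell_c^2$. Yu and Hinch \cite{YH} computed higher order corrections. Bead-like waves of finite size were studied numerically and asymptotically in a two-equation model by Ruyer-Quil and Kalliadasis \cite{RK}, and Blyth, Lin and Tseluiko \cite{BLT} extended the formal matching to fully curved drops under an inclined plate. The rigorous results on traveling waves on a fibre that we know of concern long-wave models \cite{JTC,TJC}.

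For the free boundary Navier-Stokes equations, the theory of traveling waves has been developed over flat beds. Leoni and Tice \cite{LT} constructed small solitary waves generated by an external stress or force, and inclined beds were treated in \cite{KT}. Banihashemi and Nguyen \cite{BN} obtained large, slow periodic waves generated by a large external stress. With gravity as the only driving force, Stevenson and Tice \cite{ST} constructed shallow bores, and Abraham and Wheeler \cite{AW} constructed global branches of periodic roll waves. None of these works yields large solitary waves, or solitary waves without external forcing.

One is thus led to ask whether the Navier-Stokes equations have solutions describing a single bead that slides down a coated fibre, and whether they exhibit the critical thickness. We answer both questions in the affirmative for thin fibres. The main obstacle is that the coating vanishes in the limit, while the bead keeps a finite size and finite slopes. The limiting fluid domain has two cusps, and no long-wave model is valid throughout the fluid.

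\subsection{The free boundary problem on a fibre}
We measure lengths in units of $R_0$, and velocities in units of surface tension divided by viscosity. Two parameters remain: the Bond number $B=R_0^2/\ell_c^2>0$ and the Laplace number $\lambda\ge0$. The case $\lambda=0$ is that of the Stokes equations. We fix an arbitrary $\lambda$, and all constants may depend on it.

Let $x$ be the axial coordinate, pointing downward, and let $r$ be the distance to the axis. The fluid occupies $\Omega=\{1<r<1+h(x)\}$, with free surface $\Sigma=\{r=1+h(x)\}$ and outer unit normal $n$. All vector fields are axisymmetric and without swirl. The profile of a wave traveling with speed $c$ satisfies
\bq\label{sys}
\begin{cases}
\lambda(v-ce_x)\cdot\na v-\Delta v+\na p=Be_x,\quad \dv v=0&\text{in }\Omega,\\
(v-ce_x)\cdot n=0,\quad (\Dd v\,n)_{\rm tan}=0&\text{on }\Sigma,\\
p-n\cdot\Dd v\,n=\kappa&\text{on }\Sigma,\\
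v=0&\text{on }\{r=1\}.
\end{cases}
\eq
Here $\Dd v=\na v+(\na v)^T$ and $\kappa$ is the sum of the principal curvatures. If $s$ is the arclength of the meridian and $\tan\theta=h_x$, then $\kappa=r^{-1}\cos\theta-\theta_s$. For each $h_\infty>0$ there is a uniform solution, with $h=h_\infty$ and velocity
\[
v_\infty=B\big(\tfrac12(1+h_\infty)^2\log r-\tfrac14(r^2-1)\big)e_x .
\]

\begin{defi}
A \emph{solitary wave} is a solution of \eqref{sys} with $c>0$ and nonconstant $h>0$, such that $h$, $v$, $\na p$ have finite norms in $C^{3,1/2}$, $C^{2,1/2}$, $C^{1/2}$ respectively, and $(h,v)\to(h_\infty,v_\infty)$ as $|x|\to\infty$ for some $h_\infty>0$.
\end{defi}

The cross-section of the film has area $2\pi A$. We will use the notation
\bq\label{def:t}
A=h+\tfrac12h^2,\qquad A_\infty=h_\infty+\tfrac12h_\infty^2,\qquad dt=\frac{ds}{A},\qquad u=\log\frac{A}{A_\infty}.
\eq
A unit interval of $t$ corresponds to a piece of film that is about as long as it is thick. We call a profile \emph{$M$-regular} if
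\bq\label{reg}
A_\infty/M\le A\le M,\qquad \cos\theta\ge1/M,\qquad \|u_t\|_{C^{2,1/2}(\Rr,\,dt)}\le M.
\eq
These bounds involve no smallness, and they put no upper limit on the ratio $h/h_\infty$.

\subsection{Main results}
When $B=0$, there is a static bead of each amplitude $a>0$ that meets the fibre tangentially \cite{Carroll}. It is the piece of an unduloid given by
\bq\label{bead}
re^{i\theta}=1+\frac a2+\frac a2e^{-i\kappa_as},\qquad |s|\le\frac{\pi}{\kappa_a},\qquad \kappa_a=\frac2{2+a}.
\eq
Let $h_a(x)$ be its thickness, centered at $x=0$ and extended by zero, and let $\cV_a$ be its volume.

A moving bead is joined to the coating by two menisci, governed by the equation of Landau and Levich \cite{LL} and Bretherton \cite{Bretherton}:
\bq\label{LLB}
H^3H_{XXX}=H-1.
\eq
The rear meniscus $H_-$ tends to $1$ as $X\to-\infty$, and its second derivative tends to a constant $P>0$ as $X\to+\infty$. The front meniscus $H_+$ tends to $1$ as $X\to+\infty$, and its second derivative tends to the same $P$ as $X\to-\infty$. By Proposition~\ref{prop:men} below, both exist and are unique up to translation. We set
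\bq\label{def:Lambda}
D=\sum_\pm\int_\Rr\frac{(H_\pm-1)^2}{H_\pm^3}\,dX,\qquad \Lambda_*=\frac{2\pi P}{D},\qquad \Lambda(a)=\Lambda_*\frac{(2+a)\cV_a}{4\pi^2a}.
\eq
The function $\Lambda$ increases strictly from $\Lambda(0):=\Lambda_*$ to $+\infty$ (Lemma~\ref{lem:Lambda}). The computations in \cite{YH,BLT} give $P\approx0.643$, $D\approx2.41$ and $\Lambda_*\approx1.68$. These values are not used in the proofs.

We first show that a bead of any size can slide steadily.

\begin{theo}\label{theo1}
For every $a_1>0$ there exist $b_0,C,M>0$ with the following property. If $0<a\le a_1$ and $0<B\le b_0a$, then \eqref{sys} has an $M$-regular solitary wave with $\max h=h(0)=a$. It converges exponentially to the uniform flow as $|x|\to\infty$, and it satisfies
\bq\label{est:main1}
\|h-h_a\|_{L^\infty}\le CB,\qquad c+\|v\|_{L^\infty}\le C(aB)^{3/2},
\eq
\bq\label{est:main2}
\Big|\frac{h_\infty}{\Lambda(a)B}-1\Big|+\Big|\frac{2\pi D\,(3c)^{2/3}}{B\,\cV_a}-1\Big|\le C\Big(\frac Ba\Big)^{1/2}\log\frac aB .
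\eq
\end{theo}

In an experiment it is the coating, rather than the amplitude, that is prescribed. The next theorem describes how the answer depends on its thickness.

\begin{theo}\label{theo2}
Let $\Lambda_0>0$, and consider films of thickness $h_\infty=\Lambda_0B$.

(i) Suppose that $\Lambda_0>\Lambda_*$, and let $a_0>0$ solve $\Lambda(a_0)=\Lambda_0$. There exists $M$ such that for all small $B$ the film carries an $M$-regular solitary wave. As $B\to0$ we have $h\to h_{a_0}$ uniformly, $\|v\|_{L^\infty}\to0$, and $(3c)^{2/3}/B\to\cV_{a_0}/(2\pi D)$.

(ii) Suppose that $\Lambda_0<\Lambda_*$. For every $M\ge1$ there exist $c_0,C>0$ such that every $M$-regular solitary wave on the film with $B+c+\|v\|_{L^\infty}\le c_0$ satisfies
\[
\sup h\le Ch_\infty,\qquad c\le CBh_\infty^2 .
\]
\end{theo}

We add a few comments on these statements.
\begin{itemize}
\item[(1)] In physical units the threshold is $\Lambda_*R_0^3/\ell_c^2$. Above it, the ratio $\sup h/h_\infty$ can be of order $B^{-1}$. Below it, this ratio is bounded, and the wave is at most a constant times faster than the uniform flow. The waves in (i) belong to the class considered in (ii), so the threshold is sharp within that class.
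\item[(2)] Theorem~\ref{theo1} is uniform as $a\to0$. For $B\ll a\ll1$ it gives waves with $\sup h/h_\infty\to\infty$ and $h_\infty/B\to\Lambda_*$. This is the divergence predicted in \cite{KC}, now for the full equations.
\item[(3)] Part (ii) assumes neither a single hump nor closeness to a static shape. It does assume \eqref{reg} and slow motion, and it makes no claim about the existence of small waves. We do not study uniqueness or stability.
\end{itemize}

\subsection{Method of proof}
\subsubsection{Construction of large solitary waves}
For a given profile we solve \eqref{sys} without the third line, and then read off the normal stress. This splitting goes back to Pukhnachev \cite{Pukh}. It defines the normal-Dirichlet to normal-stress operator of \cite{BN}, where slow waves are found near a large static surface. The estimates of \cite{BN} depend on a lower bound for the depth, which is not available here. We instead use weighted energy estimates of Saint-Venant type \cite{LS} in the variable $t$. They show that the normal stress is given by the lubrication formula, up to an error controlled by the nearby slope. The error is not small inside the bead, but there the whole viscous stress is weaker than gravity.

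The free boundary condition thereby becomes a third order ordinary differential equation with a nonlocal forcing. Let $\tau=(3c)^{1/3}t$ and $y=(A_\infty/A)^{1/2}$. In the limit, both menisci solve
\bq\label{yS}
y''=-\tfrac12Sy,\qquad S'=1-y^2 .
\eq
The whole bead shrinks to the point $\tau=0$, where $y$ vanishes. Across this point $y'$ changes sign and $S$ drops by the scaled weight of the bead. The matching is that of \cite{KC,YH}, and the substitution resembles the one that solves $H_{XXX}=H^{-2}$ in Airy functions \cite{DW}. What we need from \eqref{yS} is that it is regular at $y=0$ and equivalent to a cooperative system. This yields uniqueness and transversality of the menisci without numerical input. The matching conditions and the nonlocal forcing are then resolved together by the Schauder-Tychonoff theorem.

\subsubsection{The critical thickness}
Suppose that a wave is much faster than the uniform flow. A compactness argument shows that, starting from $x=-\infty$, it follows the rear meniscus and then a static bead of some amplitude $a\ge0$. Across this bead $S$ drops by $D\Lambda(a)/\Lambda_0$, whereas the front meniscus requires a drop of exactly $D$. If $\Lambda_0<\Lambda_*$, the drop is too large, and the comparison principle drives the surface into the fibre. This bounds the speed, and the amplitude is then bounded directly.

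\subsection{Organization of the paper}
Section~\ref{sec:fluid} treats the fluid equations in a given film. In Section~\ref{sec:profile} we derive the profile equation and study it near the menisci, near the crest, and in the tails. Theorems~\ref{theo1} and \ref{theo2}(i) are proved in Section~\ref{sec:exist}, and Theorem~\ref{theo2}(ii) in Section~\ref{sec:sub}. The appendix states three classical results that we use. We write $\jx=(1+\xi^2)^{1/2}$.

\section{Navier-Stokes flow in films of variable thickness}\label{sec:fluid}
In this section $A_\infty>0$ is given and the profile satisfies \eqref{reg}. It need not converge at infinity. Constants depend only on $M$ and $\lambda$.

Let $\Omega_t$ and $\Sigma_t$ be the parts of $\Omega$ and $\Sigma$ that correspond to the interval $(t-1,t+1)$. On $\Omega_t$, the functions $A$ and $h$ are comparable to $A(t)$, and $dx=A\cos\theta\,dt$. After dilation by $1/A(t)$, the meridian section of $\Omega_t$ is therefore a domain of unit size under a uniformly $C^{3,1/2}$ graph. We denote by $|f|_{k,t}$ the $C^{k,1/2}$ norm of $f$ on the dilated section, or on the dilated arc if $f$ is defined on $\Sigma$. Set
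\[
d(t)=\|u_t\|_{C^{2,1/2}(t-1,t+1)} .
\]
Since $A_x=u_t/\cos\theta$ and $\cos^2\theta=1-u_t^2/(1+2A)$, we have
\bq\label{flat}
|A^{j-1}\p_x^jA|_{3-j,t}\le Cd(t),\qquad j=1,2,3.
\eq

\subsection{Weighted estimates for the Stokes problem}
Consider the problem
\bq\label{lin}
\begin{cases}
-\Delta w+\na\varpi=f,\quad\dv w=0&\text{in }\Omega,\\
w\cdot n=0,\quad(\Dd w\,n)_{\rm tan}=g&\text{on }\Sigma,\\
w=0&\text{on }\{r=1\},
\end{cases}
\qquad \int_1^{1+h}w_x\,r\,dr=0,
\eq
where $w_x,w_r$ denote the components of $w$. We call a field \emph{admissible} if it is locally in $H^1$, vanishes on the fibre, and has the form $(w_x,w_r)=r^{-1}(\p_r\psi,-\p_x\psi)$ with $\psi=0$ on both boundaries. A weak solution is an admissible $w$ such that
\bq\label{weak}
\frac12\int_\Omega\Dd w:\Dd\tilde w=\int_\Omega f\cdot\tilde w+\int_\Sigma g\cdot\tilde w
\eq
for all admissible $\tilde w$ with bounded support. Averaging over rotations and reflections extends \eqref{weak} to nonsymmetric test fields, so a weak solution has an associated pressure. We write $\cE_t(w)=\|\na w\|_{L^2(\Omega_t)}$.

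\begin{lemm}\label{lem:lin}
There is $\beta=\beta(M)\in(0,1)$ such that the following holds, with the notation
\[
N^*(t)=\sup_{t'\in\Rr}e^{-\beta|t-t'|}N(t').
\]

(i) If $N(t)=\|Af\|_{L^2(\Omega_t)}+\|A^{1/2}g\|_{L^2(\Sigma_t)}$ is bounded, then \eqref{lin} has a unique weak solution with $\sup_t\cE_t(w)<\infty$, and $\cE_t(w)\le CN^*(t)$.

(ii) If $N_1(t)=|A^2f|_{0,t}+|Ag|_{1,t}$ is bounded, then $|w|_{2,t}+|A^2\na\varpi|_{0,t}\le CN_1^*(t)$.
\end{lemm}
\begin{proof}
Lemma~\ref{lem:korn} on the dilated section, the Poincar\'e inequality and the trace inequality give
\bq\label{cell}
\|A^{-2}\psi\|_{L^2(\Omega_t)}+\|A^{-1}w\|_{L^2(\Omega_t)}+\|A^{-1/2}w\|_{L^2(\Sigma_t)}+\cE_t(w)\le C\|\Dd w\|_{L^2(\Omega_t)}
\eq
for admissible $w$. Let $w$ be a weak solution with bounded $\cE_t(w)$. Fix $t_0$ and put $\chi=e^{-4\beta\langle t-t_0\rangle}$, so that $|\p_x^j\chi|\le C\beta A^{-j}\chi$ for $j=1,2$. The field $\tilde w$ with stream function $\chi\psi$ decays exponentially, so it may be used in \eqref{weak} after a truncation. It equals $\chi w$ on $\Sigma$, and
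\[
|\tilde w-\chi w|\le C\beta\chi A^{-1}|\psi|,\qquad |\Dd\tilde w-\chi\Dd w|\le C\beta\chi\big(A^{-1}|w|+A^{-2}|\psi|\big).
\]
Summing \eqref{cell} over the integers $j$, we obtain
\[
\sum_j\chi(j)\cE_j^2\le C\beta\sum_j\chi(j)\cE_j^2+C\sum_j\chi(j)N(j)\cE_j ,
\]
with $C$ independent of $\beta$. For small $\beta$ this yields $\cE_{t_0}^2\le C\sum_j\chi(j)N(j)^2\le CN^*(t_0)^2$. The estimate and uniqueness follow. For data with bounded support, a finite energy solution exists by \eqref{cell} and the Lax-Milgram theorem. For general data we truncate and take a weak limit, using the estimate.

For (ii), note that $N\le CN_1$. Cover the dilated section by a bounded number of small three-dimensional balls, and apply Lemma~\ref{lem:schauder} in each of them. By axial symmetry and \eqref{cell}, the $H^1$ norm of $w$ in such a ball is at most $C\sup_{|t'-t|\le1}\cE_{t'}(w)$. Now use (i).
\end{proof}

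\subsection{The normal stress}
Let $\eta=(r^2-1)/2$, so that $\Omega=\{0<\eta<A\}$. The parallel flow driven by a unit force, and its flux, are
\[
w_0(\eta,A)=\int_0^\eta\frac{A-\eta'}{1+2\eta'}\,d\eta',\qquad m(A)=\int_0^Aw_0\,d\eta=A^3\int_0^1\frac{(1-Y)^2}{1+2AY}\,dY .
\]
In particular $v_\infty=Bw_0(\eta,A_\infty)e_x$ and $3m(A)=A^3(1+O(A))$. By the kinematic condition, a solitary wave has flux
\bq\label{flux}
\int_1^{1+h}v_x\,r\,dr=q(A):=c(A-A_\infty)+Bm(A_\infty).
\eq
The natural velocity scale is $V=c+BA_\infty^2$, since $|q|\le CVA$ by \eqref{reg}. Let $v^0$ be the field with stream function
\[
\psi^0=\frac{q(A)}{m(A)}\int_0^\eta w_0(\eta',A)\,d\eta'.
\]

\begin{prop}\label{prop:stress}
There exist $V_0,V_1>0$ such that the following holds if $B,c\ge0$ and $V\le V_0$. The system \eqref{sys} without its third line has exactly one solution, up to a constant in $p$, that satisfies \eqref{flux}, $\sup_t|v|_{2,t}<\infty$ and $\|v\|_{L^\infty}\le V_1$. Moreover,
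\[
|v|_{2,t}\le CV,\qquad |v-v^0|_{2,t}\le CVd^*(t).
\]
The normal stress $\Pi=(p-n\cdot\Dd v\,n)|_\Sigma$ satisfies
\bq\label{stress}
\p_x\Pi=B-\frac{q(A)}{m(A)}-\frac{E}{A^2\cos\theta},\qquad \|E\|_{C^{1/2}(t-1,t+1)}\le CVd^*(t).
\eq
If $(A_\infty,B,c)$ converges with a positive limit for $A_\infty$, and $u$ converges in $C^3_{\rm loc}$ within the class \eqref{reg}, then $E$ converges locally uniformly.
\end{prop}
\begin{proof}
The field $v^0$ vanishes on the fibre and has flux $q(A)$. It satisfies the kinematic condition because $\psi^0-c\eta$ is constant on $\Sigma$. The quotient $\psi^0/q(A)$ is a smooth function of $(\eta/A,A)\in[0,1]\times[0,M]$, and hence $|v^0|_{2,t}\le CV$.

Define $p^0(x)$ by $\p_xp^0=B-q/m$, and let
\[
f^0=\lambda(v^0-ce_x)\cdot\na v^0-\Delta v^0+\na p^0-Be_x .
\]
Since $-r^{-1}\p_r(r\p_rw_0)=1$, the terms of $f^0$ that contain no derivative of $A$ cancel. Since $\p_rw_0=0$ on $\Sigma$, every entry of $\na v^0|_\Sigma$ also contains a derivative of $A$. Therefore \eqref{flat} gives
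\bq\label{resid}
|A^2f^0|_{0,t}+|A\na v^0|_\Sigma|_{1,t}\le CVd(t).
\eq
We seek $(v,p)=(v^0+w,p^0+\varpi)$. Then $w$ must solve \eqref{lin} with
\[
f=-f^0-\lambda\big[(v^0-ce_x)\cdot\na w+w\cdot\na v^0+w\cdot\na w\big],\qquad g=-(\Dd v^0n)_{\rm tan}.
\]
For these data, $N_1(t)\le CVd(t)+C(V+|w|_{2,t})|w|_{2,t}$. Note that $(d^*)^*=d^*\le M$. For a large $C_1$ and small $V_0$, Lemma~\ref{lem:lin} shows that the solution map preserves the set
\[
\{w:\ |w|_{2,t}\le C_1Vd^*(t)\text{ for all }t\}
\]
and is a contraction in the norm $\sup_t|w|_{2,t}$. The fixed point also satisfies $|A^2\na\varpi|_{0,t}\le CVd^*(t)$. We now differentiate $\Pi=p^0+\varpi-n\cdot\Dd(v^0+w)n$ along $\Sigma$ and use \eqref{resid}. This gives \eqref{stress}.

If $\bar v$ is another solution in the stated class, then $w=\bar v-v$ solves \eqref{lin} with $g=0$ and $f=-\lambda[(\bar v-ce_x)\cdot\na w+w\cdot\na v]$. Lemma~\ref{lem:lin}(i) gives $\sup_t\cE_t(w)\le C(V_1+V)\sup_t\cE_t(w)$. Thus $w=0$ if we choose first $V_1$ and then $V_0$ small. The last assertion follows from the uniform estimates, the Arzel\`a-Ascoli theorem and uniqueness.
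\end{proof}

\section{The profile equation}\label{sec:profile}
\subsection{Reduction to a forced ordinary differential equation}
On the meridian, set $W=re^{i\theta}$ and $R=r\cos\theta$, so that $W=R+iA_s$. The formula for $\kappa$ is equivalent to Kenmotsu's linear equation \cite{Kenmotsu}
\bq\label{W}
W_s=i(1-\kappa W),\qquad\text{that is,}\qquad R_s=\kappa A_s,\quad A_{ss}=1-\kappa R .
\eq
We introduce
\[
G=R-1-\kappa A,\qquad\text{which satisfies}\qquad G_t=-A\kappa_t .
\]
Since $u_t=A_s$ and $u_{tt}=A(1-\kappa R)$, every profile obeys the identities
\bq\label{id1}
R=(1+2A-u_t^2)^{1/2},\qquad \kappa A=\frac{A-u_{tt}}{R},\qquad u_{tt}-\tfrac12u_t^2=G+\tfrac12G^2-\tfrac12\kappa^2A^2,
\eq
\bq\label{id2}
u_{ttt}=u_tu_{tt}-\kappa^2A^2u_t+RG_t .
\eq
Conversely, a function $u(t)$ with $u_t^2<1+2A$ defines a profile through $dx=A\cos\theta\,dt$, with $x=0$ at $t=0$.

Let $\delta=(3c)^{1/3}$. By \eqref{stress}, the difference $\Pi-\kappa$ is constant if and only if
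\bq\label{prof}
G_t=\Phi+\delta^3\phi,\qquad \Phi:=A^2\cos\theta\Big(\frac{q(A)}{m(A)}-B\Big),
\eq
holds with $\phi=\delta^{-3}E$. The constant can be absorbed into $p$, so this is the remaining boundary condition. In the rest of this section, $\phi$ is a \emph{given} continuous function. By \eqref{id1} and \eqref{id2}, equation \eqref{prof} is then a third order ordinary differential equation for $u$ in the region $R>0$.

The variables adapted to the menisci are
\[
\tau=\delta t,\qquad U=(u,u_\tau,u_{\tau\tau}),\qquad y=e^{-u/2},\qquad S=\delta^{-2}G .
\]
We denote $\tau$-derivatives by primes. Then \eqref{prof} reads
\bq\label{Seq}
S'=\cos\theta\Big[\frac{A^3}{3m(A)}(1-y^2)-\frac{BA^2}{\delta^3}\Big(1-\frac{m(A_\infty)}{m(A)}\Big)\Big]+\phi .
\eq
Put $\ell=A_\infty/\delta$ and $\iota=\delta+\ell+B/\delta$. If $U$ lies in a bounded set and $\iota$ is small, then $A$ and $R-1$ are $O(\iota^2)$, while $\kappa A/\delta=O(\iota)$ and $BA^2/\delta^3=O(\iota^3)$. Consequently \eqref{id2} and \eqref{Seq} become
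\bq\label{Ueq}
U'=F(U)+\big(0,0,F_1(U)+R\phi\big),\qquad F(U)=(U_2,\ U_3,\ U_2U_3+1-e^{-U_1}).
\eq
Here $F_1(0)=0$. On each bounded set of values of $U$, we have for small $\iota$
\bq\label{small}
\|F_1\|_{C^2}+\|R-1\|_{C^2}+|S-U_3+\tfrac12U_2^2|\le C\iota^2 .
\eq
Suppose that $|U|$ and the $C^{1/2}(dt)$ norm of $\phi$ are at most $N$ on $(t-1,t+1)$. Since $u_t=\delta U_2$, $u_{tt}=\delta^2U_3$ and $u_{ttt}=\delta^3U_3'$, equation \eqref{Ueq} gives
\bq\label{dU}
d(t)\le C(N)\,\delta\Big(\sup_{(t-1,t+1)}|U|+\|\phi\|_{C^{1/2}(t-1,t+1)}\Big).
\eq

\subsection{The menisci}
We now study $U'=F(U)$. In this subsection $S$ stands for $u''-u'^2/2$, and the equation is equivalent to \eqref{yS} with $y>0$. If $H=e^u$ and $dX=H\,d\tau$, then it is also equivalent to \eqref{LLB}, and
\bq\label{HXX}
H_{XX}=y^2u''=Sy^2+2y'^2 .
\eq
The eigenvalues of $DF(0)$ are $1$ and $(-1\pm i\sqrt3)/2$.

For $\rho>0$ and $\sigma\in\Rr$, solve \eqref{yS} with
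\[
y(0)=0,\qquad y'(0)=\pm\rho,\qquad S(0)=\sigma,
\]
on the maximal interval $0<\pm\tau<T$ where $y>0$. We denote the corresponding solution of $U'=F(U)$ by $U_\pm(\tau;\rho,\sigma)$. The limit $\tau\to0$ corresponds to $X\to\mp\infty$, with $H_{XX}\to2\rho^2$. Note that a solution of \eqref{yS} can be continued as long as either $y$ or $S$ is bounded.

\begin{prop}\label{prop:men}
(i) One branch of the unstable manifold of $U=0$ is $U_-^*=U_-(\cdot;\rho_*,\sigma_-^*)$, $\tau<0$, for some $\rho_*,\sigma_-^*>0$. On the other branch, $y$ is unbounded.

(ii) For each $\rho>0$ there is exactly one $\sigma=\sigma^*(\rho)$ such that $U_+(\tau;\rho,\sigma)$ exists for all $\tau>0$ and tends to $0$. If $\sigma<\sigma^*(\rho)$, then $y$ is unbounded.

(iii) Let $\sigma_+^*=\sigma^*(\rho_*)$ and $U_+^*=U_+(\cdot;\rho_*,\sigma_+^*)$. Then $P=2\rho_*^2$ and $D=\sigma_-^*-\sigma_+^*>0$.

(iv) Write $\zeta=(\rho,\sigma_-,\sigma_+)$ and $\zeta^*=(\rho_*,\sigma_-^*,\sigma_+^*)$. If, for both signs, the derivative of $U_\pm(\tau;\rho,\sigma_\pm)$ at $\zeta^*$ in a direction $\dot\zeta$ tends to zero as $\tau\to\pm\infty$, then $\dot\zeta=0$.
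\end{prop}
\begin{proof}
The vector $Z=(u,u',S)$ solves
\[
Z'=(Z_2,\ Z_3+\tfrac12Z_2^2,\ 1-e^{-Z_1}),
\]
which is a cooperative system \cite{Smith}. Differences of solutions, and solutions of the linearized system, satisfy $Y_1'=Y_2$, $Y_2'=Y_3+k_1Y_2$, $Y_3'=k_2Y_1$ with continuous coefficients and $k_2>0$. This gives the following comparison principle.
\begin{quote}
(C) If all components of $Y$ are positive at some time, then they remain positive and $Y_3$ increases.
\end{quote}
In particular, the open positive and negative orthants are forward invariant for $Z$. In the positive orthant $y'<0$ and $y''<0$, so $y$ reaches zero in finite time with $y'<0$. In the negative orthant $y>1$, $y'>0$ and $y''>0$, so $y$ is unbounded. The unstable eigenvector is $(1,1,1)$, and (i) follows after a translation in $\tau$.

For (ii), let $I_+$ be the set of $\sigma$ for which $y$ returns to zero. Let $I_-$ be the set of $\sigma$ for which $Z$ enters the negative orthant. These sets are disjoint, and they are open because the zeros of $y$ are simple. If $\sigma>2\rho^2$, then $S\ge\sigma$ and $y'^2+\sigma y^2/2\le\rho^2$ while $y$ increases. Thus $y$ stays below $1$ and turns back, so $\sigma\in I_+$. If $\sigma<-1/\rho$, then $y'\ge\rho$ while $S<0$, and $S\le\sigma+\tau$. Thus $y$ exceeds $1$ before $S$ vanishes, so $\sigma\in I_-$. Hence some $\sigma$ belongs to neither set.

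We claim that $Z\to0$ for any such $\sigma$. We use the Lyapunov function
\bq\label{lyap}
L=S(1-y^2)-2y'^2,\qquad L'=(1-y^2)^2,
\eq
of a type familiar for third order equations \cite{KH}. Suppose that $L>0$ at some time. From then on, either $S>0$ and $y<1$, or $S<0$ and $y>1$. In both cases $|S|$ increases. In the first case $y'$ becomes negative and $\sigma\in I_+$. In the second case $y'$ becomes positive and $\sigma\in I_-$. Therefore $L\le0$ throughout, and $S'=1-y^2$ is square integrable. It follows that the solution is global and that $y-1\in L^2(0,\infty)$.

Let $\chi$ be a test function with integral one. For large $T$ we have
\[
\int y(T+\tau)\chi''(\tau)\,d\tau=-\frac12\int(Sy)(T+\tau)\chi(\tau)\,d\tau .
\]
As $T\to\infty$, the left side tends to zero, and the right side equals $-\frac12S(T)(1+o(1))+o(1)$. Hence $S\to0$. The first equation in \eqref{yS} now gives $y\to1$ and $y'\to0$, proving the claim.

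Near $\tau=0$ we have the expansion
\bq\label{exp0}
u=-2\log(\rho\tau)+\tfrac16\sigma\tau^2+O(\tau^3),
\eq
with a remainder that is analytic in $(\tau,\sigma)$. So if $\sigma_1>\sigma_2$, the difference of the corresponding vectors $Z$ has positive components for small $\tau>0$. By (C), the two solutions cannot both tend to zero. Thus $\Rr\setminus(I_+\cup I_-)$ is a single point $\sigma^*(\rho)$, and $I_-=(-\infty,\sigma^*(\rho))$. This proves (ii).

The formula for $P$ follows from \eqref{HXX}. Integrating \eqref{lyap} along the two menisci gives
\[
\sigma_-^*-2\rho_*^2=\int_{-\infty}^0(1-y^2)^2\,d\tau,\qquad 2\rho_*^2-\sigma_+^*=\int_0^\infty(1-y^2)^2\,d\tau .
\]
Since $(1-y^2)^2d\tau=(H-1)^2H^{-3}dX$, their sum is (iii).

Finally we prove (iv). By Lemma~\ref{lem:dich}, the solutions of the linearization about $U_-^*$ that decay at $-\infty$ are the multiples of $(U_-^*)'$. In the variables $(y,y',S)$, the first component of $(U_-^*)'$ at $\tau=0$ is $-\rho_*\ne0$, while that of the derivative in $\zeta$ is zero. Hence that derivative vanishes, and $\dot\rho=\dot\sigma_-=0$. By \eqref{exp0} and (C), the $S$-component of $\p_\sigma Z$ along $U_+^*$ is positive and increasing. It does not decay, so $\dot\sigma_+=0$.
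\end{proof}

\subsection{Passage through the crest}
Let $\alpha=a+a^2/2$. On the static bead \eqref{bead} we have $\kappa=\kappa_a$, $G=0$ and $A=\alpha\cos^2(\kappa_as/2)$. In terms of $\xi=\alpha t$, this reads
\[
A=\alpha z_a^{-2},\qquad z_a(\xi)=(1+\kappa_a^2\xi^2/4)^{1/2}.
\]
Denote by $\theta_a$ the angle of the static bead, and set
\bq\label{nu}
\gamma=z_a^{-4}\cos\theta_a,\qquad \nu(a)=\int_\Rr\gamma\,d\xi=\frac{\cV_a}{2\pi\alpha}.
\eq
Then \eqref{def:Lambda} becomes
\bq\label{Lnu}
\Lambda(a)=\frac{2P\,\nu(a)}{D\,\kappa_a^2}.
\eq

\begin{lemm}\label{lem:Lambda}
The function $\nu$ is continuous and positive on $[0,\infty)$, with $\nu(0)=\pi$. The function $\Lambda$ is a strictly increasing bijection from $[0,\infty)$ onto $[\Lambda_*,\infty)$.
\end{lemm}
\begin{proof}
We have $\cos\theta_a=(1+\kappa_aA)(1+2A)^{-1/2}$ and $\kappa_a\alpha=a$. Substituting $\varphi=\kappa_as/2$ and writing $Y=\cos^2\varphi$, we get
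\[
\frac{\nu(a)}{\kappa_a^2}=(2+a)\int_{-\pi/2}^{\pi/2}Y(1+aY)\,\frac{(1+a/2)^2}{\sqrt{1+a(2+a)Y}}\,d\varphi .
\]
The logarithmic derivative in $a$ of the last quotient is at least $\frac2{2+a}-\frac1{1+a}\ge0$. All the assertions follow.
\end{proof}

We next consider solutions of \eqref{prof} with a crest at $t=0$. We write the parameters and the initial data as
\bq\label{par}
\delta=\alpha\eps,\quad A_\infty=\mu\alpha\eps^2,\quad B=b\alpha\eps^2,\qquad A(0)=\alpha,\quad u_t(0)=0,\quad S(0)=\sigma .
\eq
Thus $\tau=\eps\xi$ and $\kappa(0)=\kappa_a-\alpha\eps^2\sigma$. We also set
\bq\label{par2}
\rho=\tfrac12\kappa_a\sqrt\mu,\qquad \sigma_\pm=\sigma\mp\tfrac12b\,\nu(a).
\eq

\begin{lemm}\label{lem:crest}
Let $a,\mu,\mu^{-1},b\in(0,N]$, $|\sigma|\le N$ and $\int_{-1}^1|\phi|\,d\tau\le N$. There exists $\tau_1=\tau_1(N)\in(0,1)$ such that for small $\eps$ the solution of \eqref{prof}, \eqref{par} exists for $|\tau|\le\tau_1$, and has the following properties there.

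(i) The function $A$ is comparable to $\alpha\jx^{-2}$, and $A<\alpha$ for $\tau\ne0$. Moreover,
\[
R\ge\tfrac12,\qquad |u_t|\le C\jx^{-1},\qquad |u_{tt}|\le C\jx^{-2},\qquad |h(x)-h_a(x)|\le C\alpha\eps^2 .
\]

(ii) For each fixed $\tau_0\in(0,\tau_1)$,
\[
|U(\tau)-U_\pm(\tau;\rho,\sigma_\pm)|\le C\Big(\eps+\int_{-\tau_1}^{\tau_1}|\phi|\,d\tau\Big)\qquad\text{for }\tau_0\le\pm\tau\le\tau_1 .
\]
The constants and the smallness of $\eps$ depend only on $N$, and in (ii) also on $\tau_0$.
\end{lemm}
\begin{proof}
Let $z=(\alpha/A)^{1/2}$, so that $y=\sqrt\mu\,\eps z$ and $BA^2/\delta^3=b\eps^{-1}z^{-4}$. The last identity in \eqref{id1} and the relation $G_t=-A\kappa_t$ give
\bq\label{zeq}
z_{\xi\xi}=-\frac{\eps^2}2S\Big(1+\frac G2\Big)z+\frac{\kappa^2}{4z^3},\qquad \kappa_\xi=-\alpha\eps^2z^2S_\xi .
\eq
The static profile solves $(z_a)_{\xi\xi}=\kappa_a^2/(4z_a^3)$, with the same initial data as $z$.

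\underline{Step 1.} Consider an interval around $0$, contained in $|\tau|\le\tau_1$, on which $z_a/2\le z\le2z_a$ and $R\ge1/2$. There $y\le C$, and \eqref{Seq} gives $|S'|\le C+C\eps^{-1}\jx^{-4}+|\phi|$. Hence $S$ has bounded variation, and by \eqref{zeq},
\[
|S|\le C,\qquad |G|\le C\eps^2,\qquad |\kappa-\kappa_a|\le C\eps^2\jx^2 .
\]
It follows that $|(z-z_a)_{\xi\xi}|\le C\jx^{-4}|z-z_a|+C\eps^2\jx$. We apply Gronwall's inequality to the running maximum of $|(z-z_a)_\xi|$, using the integrability of $\jx^{-3}$. This yields
\bq\label{zz}
|(z-z_a)_\xi|\le C\eps^2\jx^2,\qquad |z-z_a|\le C\eps^2\jx^3 .
\eq
Here $\eps^2\jx^2\le\eps^2+\tau_1^2$, and the constants do not depend on $\tau_1$. For small $\tau_1$ and $\eps$, we deduce that $|z-z_a|\le z_a/4$, that $\kappa>0$, and that $R=1+G+\kappa A\ge3/4$. By continuity, the solution exists and these bounds hold for all $|\tau|\le\tau_1$.

The bounds on $u_t=-2\alpha z_\xi/z$ and $u_{tt}$ follow from \eqref{zz} and \eqref{id1}. Also $z_{\xi\xi}>0$ for $|\xi|\le1$, and $\xi z_\xi>0$ for $|\xi|\ge1$ by \eqref{zz}. Thus $A<\alpha$ for $\tau\ne0$. Since $\cos\theta=(1+G+\kappa A)(1+2A)^{-1/2}$, we further have
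\bq\label{cc}
|z^{-2}-z_a^{-2}|+|\cos\theta-\cos\theta_a|\le C\eps^2 .
\eq
Now $x_\xi=z^{-2}\cos\theta$. At equal values of $\xi$, the two profiles therefore differ by $O(\alpha\eps^2)$ in height and by $O(\eps^2\jx)$ in position. The slope of $h_a$ at that point is $O(\alpha\jx^{-1})$, and its second derivative is $O(\alpha)$ on $\Rr$. This gives $|h-h_a|\le C\alpha\eps^2$ and completes the proof of (i).

\underline{Step 2.} We treat $\tau\ge0$, the other side being analogous. By (i), both $A$ and $1-\cos\theta$ are $O(\jx^{-2})$. Moreover $\eps^{-1}z^{-4}m(A_\infty)/m(A)=O(\eps^3)$. Together with \eqref{cc}, this turns \eqref{Seq} into
\[
S'=1-y^2-\eps^{-1}b\,\gamma(\xi)+\phi+O(\jx^{-2}).
\]
We remove the contribution of the bead by setting
\[
\tilde y=y-\sqrt\mu\,\eps\big(z_a-\tfrac12\kappa_a\xi\big),\qquad \tilde S=S-b\int_\xi^\infty\gamma .
\]
Then $(\tilde y,\tilde y',\tilde S)(0)=(0,\rho,\sigma_+)$, and
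\[
y-\tilde y=O(\eps),\qquad y'-\tilde y'=O(\jx^{-2}),\qquad S-\tilde S=O(\jx^{-3}).
\]
Step 1 gives $|\kappa^2z^{-3}-\kappa_a^2z_a^{-3}|\le C\eps^2$. Using this in \eqref{zeq}, together with $y\le C\eps\jx$, we find
\[
\tilde y''=-\tfrac12\tilde S\tilde y+O(\eps),\qquad \tilde S'=1-\tilde y^2+\phi+O(\eps+\jx^{-2}).
\]
Since $\int\jx^{-2}d\tau\le\pi\eps$, the triple $(\tilde y,\tilde y',\tilde S)$ solves \eqref{yS} up to an error of size $C(\eps+\int|\phi|)$ in $L^1(0,\tau_1)$. After decreasing $\tau_1$, the exact solution with the same data is bounded on $[0,\tau_1]$ and satisfies $y\ge\rho\tau/2$. Gronwall's inequality bounds the difference by $C(\eps+\int|\phi|)$. For $\tau\ge\tau_0$ we have $\jx^{-1}\le C\eps$ and $y\ge1/C$, and \eqref{id1} gives $u''=S+u'^2/2+O(\eps^2)$. This proves (ii).
\end{proof}

\subsection{The tails}
Fix $\tau_0>0$. Let $\cX_\pm$ be the space of continuous functions on $\{\pm\tau\ge\tau_0\}$ with finite norm $\sup e^{|\tau|/4}|\cdot|$. The menisci $U_\pm^*$ belong to $\cX_\pm$. Let $\mathcal N_\pm\subset\Rr^3$ consist of the values at $\pm\tau_0$ of the decaying solutions of $Y'=DF(U^*_\pm)Y$. By Lemma~\ref{lem:dich}, $\dim\mathcal N_-=1$ and $\dim\mathcal N_+=2$. Let $Q_\pm$ be the orthogonal projection onto $\mathcal N_\pm$.

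\begin{lemm}\label{lem:tail}
Let $Y_0\in\mathcal N_\pm$, and suppose that $|Y_0|+\iota+\|\phi\|_{\cX_\pm}$ is small. Then \eqref{Ueq} has a unique solution in a fixed small ball about $U_\pm^*$ in $\cX_\pm$ such that $Q_\pm(U-U_\pm^*)(\pm\tau_0)=Y_0$. It satisfies
\bq\label{tail}
|(U-U_\pm^*)(\pm\tau_0)-Y_0|\le C\big(|Y_0|^2+\iota+\|\phi\|_{\cX_\pm}\big).
\eq
In the topology of locally uniform convergence, it depends continuously on $Y_0$, $\phi$ and $(\delta,A_\infty,B)$.
\end{lemm}
\begin{proof}
The difference $Y=U-U_\pm^*$ must solve $Y'-DF(U_\pm^*)Y=f(Y)$. By \eqref{small} and $F_1(0)=0$,
\[
\|f(Y)\|_{\cX_\pm}\le C\big(\|Y\|_{\cX_\pm}^2+\iota+\|\phi\|_{\cX_\pm}\big),
\]
and $f$ has a small Lipschitz constant on a small ball. Lemma~\ref{lem:dich} and the contraction principle give a solution with $\|Y\|_{\cX_\pm}\le C(|Y_0|+\iota+\|\phi\|_{\cX_\pm})$. The homogeneous part of $Y$ equals $Y_0$ at $\pm\tau_0$, and \eqref{tail} follows. Continuity is a consequence of the Arzel\`a-Ascoli theorem and uniqueness in the closed ball.
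\end{proof}

\section{Existence of large solitary waves}\label{sec:exist}
Fix $a_1>0$. Given $a\in(0,a_1]$, $\eps>0$ and $\zeta=(\rho,\sigma_-,\sigma_+)$ near $\zeta^*$, we invert \eqref{par2}:
\bq\label{par3}
\mu=\frac{4\rho^2}{\kappa_a^2},\qquad b=\frac{\sigma_--\sigma_+}{\nu(a)},\qquad \sigma=\frac{\sigma_-+\sigma_+}2 .
\eq
We then define $c=\delta^3/3$, $A_\infty$ and $B$ by \eqref{par}. In the next proposition, $a$ and $\eps$ may depend on $\zeta$. This will allow us to prescribe either $(a,B)$ or $(h_\infty,B)$.

\subsection{The fixed point argument}
\begin{prop}\label{prop:fix}
There exist $r_0,M,C>0$, depending only on $a_1$ and $\lambda$, such that for each $r_1\in(0,r_0]$ there is $\eps_1>0$ with the following property. Let $\mathcal B$ be the closed ball of radius $r_1$ about $\zeta^*$, and let $(a,\eps):\mathcal B\to(0,a_1]\times(0,\eps_1]$ be continuous. Then for some $\zeta\in\mathcal B$ there is an $M$-regular solitary wave with the parameters \eqref{par}, \eqref{par3}. It converges exponentially at infinity, $\max h=h(0)=a$, and
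\[
|\zeta-\zeta^*|\le C\eps|\log\eps|,\qquad \|h-h_a\|_{L^\infty}\le C\alpha\eps^2,\qquad \|v\|_{L^\infty}\le C\delta^3 .
\]
\end{prop}
\begin{proof}
For $|\zeta-\zeta^*|\le\frac14\min\{\rho_*,D\}$, the parameters satisfy the hypotheses of Lemma~\ref{lem:crest} with some $N=N(a_1)$, and $\iota\le C\eps$. Take $\tau_1$ from that lemma and put $\tau_0=\tau_1/2$. The set
\[
\mathcal K=\{f:\ \|f\|_{C^{1/2}(\Rr)}\le1\}
\]
is convex and compact in the Fr\'echet space $C(\Rr)$. We will define a map from $\mathcal B\times\mathcal K$ to itself.

\underline{Step 1.} \emph{The forcing and the mismatch.} Given $(\zeta,f)\in\mathcal B\times\mathcal K$, set
\[
\omega(t)=\big(\eps+\langle\alpha t\rangle^{-1}\big)e^{-\langle\delta t\rangle/4},\qquad \phi=\eps^{-1/2}\omega f .
\]
Then $|\omega_t|\le C\omega$, and
\bq\label{J}
J:=\int_{-1}^1|\phi|\,d\tau+\|\phi\|_{\cX_-}+\|\phi\|_{\cX_+}\le C\eps^{1/2}|\log\eps| .
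\eq
Let $U^{\rm in}$ be the solution on $|\tau|\le\tau_1$ given by Lemma~\ref{lem:crest}. Let $U_\pm^{\rm out}$ be the solution given by Lemma~\ref{lem:tail} with $Y_0=Q_\pm(U^{\rm in}-U_\pm^*)(\pm\tau_0)$. This is legitimate for small $r_0$ and $\eps_1$, because $|Y_0|\le C(|\zeta-\zeta^*|+\eps+J)$. The mismatch
\[
\cM=\big((U^{\rm in}-U_-^{\rm out})(-\tau_0),\ (U^{\rm in}-U_+^{\rm out})(\tau_0)\big)
\]
lies in the three-dimensional space $\mathcal N_-^\perp\times\mathcal N_+^\perp$. By Lemma~\ref{lem:crest}(ii) and \eqref{tail},
\bq\label{mis}
\cM=\cL(\zeta-\zeta^*)+O\big(|\zeta-\zeta^*|^2+\eps+J\big).
\eq
Here $\cL$ is the derivative at $\zeta^*$ of the map with the two components $(I-Q_\pm)U_\pm(\pm\tau_0;\rho,\sigma_\pm)$. If $\cL\dot\zeta=0$, then both derivatives in the direction $\dot\zeta$ have their data in $\mathcal N_\pm$, so they decay. By Proposition~\ref{prop:men}(iv), $\cL$ is invertible.

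\underline{Step 2.} \emph{The fluid domain.} Fix $\chi\in C_c^\infty(-\tau_1,\tau_1)$ equal to $1$ near $[-\tau_0,\tau_0]$, and set
\[
u=\chi(\tau)u^{\rm in}+(1-\chi(\tau))u_\pm^{\rm out}.
\]
We claim that
\bq\label{domega}
d(t)\le C\omega(t)\qquad\text{for all }t .
\eq
Consider first $|\tau|\le\tau_0$, where $\omega\ge\jx^{-1}/C\ge\eps/C$. Lemma~\ref{lem:crest}(i) bounds $u_t$ and $u_{tt}$ by $C\omega$. In \eqref{id2}, the factors $R$ and $\kappa A$ are bounded, $\Phi=O(\eps^2)$, and $\delta^3\phi$ has local $C^{1/2}$ norm $O(\eps^{5/2}\omega)$. Hence $|u_{ttt}|\le C\omega$. It follows that $R$ and $\kappa A$ have bounded $t$-derivatives and that $\Phi_t=O(\eps^2)$. Now \eqref{id2} gives the H\"older bound for $u_{ttt}$.

For $|\tau|\ge\tau_0$, the vectors $U^{\rm in}$ and $U^{\rm out}_\pm$ and the local $C^{1/2}$ norm of $\phi$ are $O(e^{-|\tau|/4})$. Hence \eqref{dU} gives \eqref{domega} for both pieces. The cutoff does no harm, since its $t$-derivatives are $O(\delta)$. This proves the claim.

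We also have $y\le C$ and $A\le\alpha$ everywhere. Moreover $R\ge1/2$ for $|\tau|\le\tau_0$, and $R=1+O(\eps^2)$ for $|\tau|\ge\tau_0$. So $u$ defines an $M$-regular profile, with $M$ independent of $\eps$, $\zeta$ and $f$.

\underline{Step 3.} \emph{The new forcing.} Since $V\le C\delta^3$, Proposition~\ref{prop:stress} applies for small $\eps_1$ and produces a function $E$. The weight satisfies
\[
\omega(t')\le C\langle t-t'\rangle e^{\delta|t-t'|/4}\omega(t).
\]
Once $\delta\le2\beta$, this and \eqref{domega} give $d^*\le C\omega$. Therefore
\bq\label{Eomega}
\|\delta^{-3}\omega^{-1}E\|_{C^{1/2}(\Rr)}\le C .
\eq
Define
\[
\mathcal T(\zeta,f)=\big(\zeta-\cL^{-1}\cM,\ \eps^{1/2}\delta^{-3}\omega^{-1}E\big).
\]
By \eqref{J} and \eqref{mis}, the first component lies within $C(r_1^2+\eps^{1/2}|\log\eps|)$ of $\zeta^*$. By \eqref{Eomega}, the second has norm at most $C\eps^{1/2}$. Choosing $r_0$ and then $\eps_1$ small, we see that $\mathcal T$ maps $\mathcal B\times\mathcal K$ into itself. It is continuous, by continuous dependence for ordinary differential equations and the last assertions of Lemma~\ref{lem:tail} and Proposition~\ref{prop:stress}. The Schauder-Tychonoff theorem provides a fixed point.

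\underline{Step 4.} \emph{Conclusion.} At the fixed point, $\cM=0$ and $\phi=\delta^{-3}E$. The inner and outer solutions solve the same equation and agree at $\pm\tau_0$, so they coincide where both are defined. Hence $u$ solves \eqref{prof} on $\Rr$ with $\phi=\delta^{-3}E$. After adding a constant to $p$, we obtain a solution of \eqref{sys}. Since $U^{\rm out}_\pm\in\cX_\pm$ and $|v-v^0|_{2,t}\le C\delta^3\omega$, it converges exponentially to the uniform flow.

Estimate \eqref{Eomega} now gives $|\phi|\le C\omega$, which improves \eqref{J} to $J\le C\eps|\log\eps|$. For small $r_0$, \eqref{mis} then yields the bound on $\zeta-\zeta^*$.

For $|\tau|\le\tau_1$, the assertions about $h$ are contained in Lemma~\ref{lem:crest}(i). For $|\tau|\ge\tau_1$ we have $h\le C\alpha\eps^2$. The same bound holds there for $h_a$, because it holds at $\tau=\pm\tau_1$ and $h_a$ is nonincreasing in $|x|$.
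\end{proof}

\subsection{Proofs of Theorems \ref{theo1} and \ref{theo2}(i)}
From \eqref{nu}, \eqref{Lnu}, \eqref{par} and \eqref{par3} we obtain
\bq\label{laws}
\frac{A_\infty}B=\frac\mu b=j(\zeta)\Lambda(a),\qquad (3c)^{2/3}=\frac{\alpha B}b=\frac{B\,\cV_a}{2\pi(\sigma_--\sigma_+)},
\eq
where
\[
j(\zeta)=\frac{\rho^2}{\rho_*^2}\,\frac D{\sigma_--\sigma_+},\qquad j(\zeta^*)=1 .
\]

\begin{proof}[Proof of Theorem~\ref{theo1}]
Given $a$ and $B$, apply Proposition~\ref{prop:fix} with $r_1=r_0$, with $a$ constant, and with $\eps(\zeta)=(B/(\alpha b))^{1/2}$. Then $\eps$ is comparable to $(B/a)^{1/2}$, so $\eps\le\eps_1$ if $b_0$ is small. The resulting wave has the prescribed Bond number and satisfies \eqref{est:main1}. Since $h_\infty=A_\infty(1+O(\eps^2))$, estimate \eqref{est:main2} follows from \eqref{laws} and $|\zeta-\zeta^*|\le C\eps|\log\eps|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}(i)]
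Take $a_1=2a_0$, and define
\[
a(\zeta)=\Lambda^{-1}\Big(\frac{\Lambda_0+\frac12\Lambda_0^2B}{j(\zeta)}\Big),\qquad \eps(\zeta)=\Big(\frac B{\alpha b}\Big)^{1/2},
\]
where $\alpha$ and $b$ are evaluated at $a(\zeta)$. If $r_1$ and $B$ are small, Lemma~\ref{lem:Lambda} shows that $a$ is a continuous map from $\mathcal B$ to $[a_0/2,a_1]$. For small $B$, Proposition~\ref{prop:fix} thus yields a solitary wave with Bond number $B$. By \eqref{laws} it has $A_\infty=\Lambda_0B+\frac12\Lambda_0^2B^2$, that is, $h_\infty=\Lambda_0B$. As $B\to0$ we have $\zeta\to\zeta^*$ and $a\to a_0$, and the stated limits follow.
\end{proof}

\section{Solitary waves on subcritical films}\label{sec:sub}
We now prove Theorem~\ref{theo2}(ii). Fix $\Lambda_0<\Lambda_*$ and $M$, and consider an $M$-regular solitary wave with $h_\infty=\Lambda_0B$. If $B+c+\|v\|_{L^\infty}$ is small, its velocity is the one in Proposition~\ref{prop:stress}. The profile then solves \eqref{prof} with $\phi=\delta^{-3}E$. In particular,
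\bq\label{crude}
y^2\le M,\qquad |G_t+BA^2\cos\theta|\le CV,\qquad |\kappa_s-B\cos\theta|\le CVA^{-2}.
\eq

\subsection{Bound for the speed}
\begin{prop}\label{prop:speed}
If $B+c+\|v\|_{L^\infty}$ is sufficiently small, then $c\le CB^3$.
\end{prop}
\begin{proof}
Suppose not. Then there is a sequence of waves with $B+c+\|v\|_{L^\infty}\to0$ and $c/B^3\to\infty$. We suppress the index and pass to subsequences freely. Along this sequence $\iota\to0$ and $V\le\delta^3$, so
\bq\label{phid}
\|\phi\|_{C^{1/2}(t-1,t+1)}\le Cd^*(t)\le C .
\eq

\underline{Step 1.} \emph{Passage to the limit.} Suppose that $U$ is uniformly bounded on an open $\tau$-interval. Then $d\le C\delta$ on its compact subintervals, by \eqref{dU} and \eqref{phid}. Elsewhere $d\le M$, and a fixed distance in $\tau$ is a distance of order $1/\delta$ in $t$. Hence $d^*\to0$ and $\phi\to0$ locally uniformly on the interval.

Since $\phi$ is bounded, \eqref{Ueq} propagates a bound on $U$ at one point to a neighborhood whose size depends only on that bound. Iterating, we obtain the following fact.
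\begin{quote}
(L) If $U$ converges at one value of $\tau$, then it converges to the corresponding solution of $U'=F(U)$, locally uniformly on the maximal interval of that solution.
\end{quote}
By \eqref{crude}, $y$ must be bounded on any such limit.

\underline{Step 2.} \emph{The rear meniscus.} Let $r_1>0$ be small and fixed. If $\sup|U|\le r_1$, then \eqref{dU} and \eqref{phid} give $\sup|\phi|\le C\delta\sup|U|$. It follows that
\[
|U'-DF(0)U|\le C(r_1+\iota)\sup|U| .
\]
Since $DF(0)$ is hyperbolic, this forces $U=0$, which is excluded. On the other hand, $U\to0$ as $\tau\to-\infty$ for each wave, by \eqref{reg} and interpolation. So we may translate each wave to make $|U|\le r_1$ for $\tau\le0$ and $|U(0)|=r_1$.

By Step 1, the limit is a nonzero orbit in the local unstable manifold. By (L) and Proposition~\ref{prop:men}(i), it is a translate of $U_-^*$. After another translation, $U\to U_-^*$ locally uniformly on $(-\infty,0)$.

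\underline{Step 3.} \emph{The crest.} Set
\[
k=\frac{\delta^2}{A_\infty}=\frac\delta\ell,\qquad K=\frac{1-\kappa}k ,
\]
and assume that $k\to k_0\in[0,\infty]$. By \eqref{id1}, we have $K=y^2U_3+O(\iota^2)$ when $U$ is bounded. Also $A_s^2/(kA)=4y'^2$. In view of \eqref{HXX} and \eqref{small}, we can choose points $\tau<0$ tending to zero so slowly that, at these points, $A_s>0$ and
\bq\label{start}
y\to0,\qquad \frac\iota y\to0,\qquad K\to P,\qquad S\to\sigma_-^*,\qquad \frac{A_s^2}{kA}\to2P .
\eq
At the same points $A=\delta\ell/y^2\to0$ and $A/k=\ell^2/y^2\to0$. We measure $s$ from there, and write $A_0$, $y_0$ for the values at $s=0$.

Fix $s_1>0$. Let $I=[0,s_2]$, where $s_2$ is the first positive $s$ at which $A_s=0$, or $K=P/2$, or $s=s_1$. At $s=0$ we have $1+A-R\ge A_s^2/2\ge kPA/2$. On $I$, \eqref{W} gives $(1+A-R)_s=kKA_s\ge kPA_s/2$. Hence $1+A-R\ge kPA/2$ on $I$. Since $r\ge1+A-A^2/2$, we deduce
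\bq\label{slope}
A_s^2=(r-R)(r+R)\ge r-R\ge\tfrac12A(kP-A)\qquad\text{on }I .
\eq
Splitting $I$ at $A=kP/2$, we find that its length in $\tau$ is
\bq\label{short}
\delta\int_I\frac{ds}A\le C\delta\big((kA_0)^{-1/2}+s_1k^{-1}\big)=C(y_0+s_1\ell)\to0 .
\eq
By \eqref{crude}, $|K_s|\le B/k+Cy^2\delta/A$, and $B/k=\ell^2B/A_\infty\to0$. Therefore $K\to P$ uniformly on $I$. So $I$ ends either at a zero of $A_s$ or at $s_1$.

Suppose that $k_0P\ge1$. Then $\kappa\le o(1)$ on $I$, and $A_{ss}=1-\kappa R\ge1/2$. Thus $s_2=s_1$ and $A(s_1)\ge s_1^2/4$. This contradicts $A\le M$ if $s_1=3\sqrt M$. Hence
\[
\kappa_0:=1-k_0P\in(0,1].
\]
We now take $s_1=2\pi/\kappa_0$. By \eqref{W}, the function $w=(W-1)/k$ solves $w_s=i(K-\kappa w)$, and $w(0)\to0$ by \eqref{start}. Consequently
\[
w-\frac P{\kappa_0}\big(1-e^{-i\kappa_0s}\big)\to0\qquad\text{uniformly on }I .
\]
Since $\operatorname{Im}w=A_s/k\ge0$ on $I$, we have $\limsup s_2\le\pi/\kappa_0$. So $A_s(s_2)=0$.

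Let $a=h(s_2)$ and $\alpha=A(s_2)$, so that $w(s_2)=a/k$. By \eqref{slope}, $\alpha\ge kP$, and so $w(s_2)$ stays away from zero. It follows that $s_2\to\pi/\kappa_0$ and $a/k\to2P/\kappa_0$. Hence $a\to a_0:=2(1-\kappa_0)/\kappa_0\ge0$, and $\kappa_{a_0}=\kappa_0$.

Define $\eps,\mu,b,\sigma$ at this crest by \eqref{par}. Using $\alpha=a/\kappa_a$, we get
\[
\mu=\frac\alpha k\to\frac{2P}{\kappa_0^2},\qquad \eps=\frac\ell\mu\to0,\qquad b=\frac{\mu B}{A_\infty}\to\frac{2P}{\kappa_0^2\Lambda_0}.
\]
By \eqref{crude}, $|S_s|\le C\delta/A+b$ on $I$. So $\sigma$ is bounded, in view of \eqref{start} and \eqref{short}, and we may assume that it converges. Then \eqref{par2}, \eqref{Lnu} and Lemma~\ref{lem:Lambda} give $\rho\to\rho_*$ and $\sigma_\pm\to\bar\sigma_\pm$, with
\bq\label{heavy}
\bar\sigma_--\bar\sigma_+=\frac{\Lambda(a_0)}{\Lambda_0}D\ge\frac{\Lambda_*}{\Lambda_0}D>D .
\eq

\underline{Step 4.} \emph{The front meniscus.} By \eqref{short}, the crest lies at $\tau=o(1)$, and we translate it to $\tau=0$. Lemma~\ref{lem:crest} applies, since $\phi$ is bounded. It shows that $U$ is bounded on compact subsets of $0<|\tau|<\tau_1$. By Step 1 and dominated convergence, $\int_{-\tau_1}^{\tau_1}|\phi|\,d\tau\to0$. Lemma~\ref{lem:crest}(ii) now gives
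\[
U\to U_\pm(\cdot;\rho_*,\bar\sigma_\pm)\qquad\text{on }0<\pm\tau\le\tau_1 .
\]
Comparison with Step 2 shows that $\bar\sigma_-=\sigma_-^*$. By \eqref{heavy} and Proposition~\ref{prop:men}(iii), $\bar\sigma_+<\sigma_+^*$. Then $y$ is unbounded along $U_+(\cdot;\rho_*,\bar\sigma_+)$, by Proposition~\ref{prop:men}(ii). This contradicts (L) and $y^2\le M$.
\end{proof}

\subsection{Bound for the amplitude}
\begin{proof}[Proof of Theorem~\ref{theo2}(ii)]
The bound for $c$ is Proposition~\ref{prop:speed}, and it gives $V\le CB^3$. We now write
\[
H=A/B\ge\Lambda_0/M,\qquad K=(1-\kappa)/B .
\]
By \eqref{crude},
\bq\label{Ks}
K_s\le-M^{-1}+CH^{-2},\qquad |K_s|\le C_1 .
\eq

\underline{Step 1.} We show that $K\le C$. Let $K_0>\Lambda_0$ be a large constant, and take $B\le1/K_0$. Suppose that $K\ge K_0$ on an $s$-interval $I$ of length one. Where $\kappa\ge0$, the bounds $R\le1+A$ and $\kappa\le1$ give $A_{ss}=1-\kappa R\ge BK-A$. Where $\kappa<0$, we have $A_{ss}\ge1\ge BK_0$. Hence $H_{ss}+H\ge K_0$ on $I$. If $s\pm l\in I$, it follows that
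\[
\begin{aligned}
H(s+l)+H(s-l)&=2H(s)\cos l+\int_{-l}^l\sin(l-|s'|)\,(H_{ss}+H)(s+s')\,ds'\\
&\ge2K_0(1-\cos l).
\end{aligned}
\]
So the subset of $I$ where $H\le K_0^{1/2}$ has diameter at most $CK_0^{-1/4}$. Therefore $\int_IH^{-2}ds\le CK_0^{-1/4}$. If $K_0$ is large enough, \eqref{Ks} shows that $K$ is strictly smaller at the right end of $I$ than at the left end.

As $s\to-\infty$, $K$ tends to a limit smaller than $\Lambda_0$. Suppose that $K$ reaches $K_0+C_1$, and let $s_0$ be the first such point. Then $K\ge K_0$ on $[s_0-1,s_0]$, so $K(s_0-1)>K(s_0)$. This is impossible, and hence $K\le K_0+C_1$.

\underline{Step 2.} By Step 1,
\bq\label{hxx}
h_{xx}\cos^3\theta=\frac{\cos\theta}{1+h}-\kappa\le C_2B-\frac h{1+M}.
\eq
In particular $h_{xx}\le CB$. Since $h>0$ on $\Rr$, Taylor's formula gives $h_x^2\le CBh$.

Let $a=\sup h$. We may assume that $a>2h_\infty$ and $a\ge4(1+M)C_2B$, since otherwise there is nothing to prove. Then the supremum is attained, and \eqref{hxx} gives $h_{xx}\le-a/(4(1+M))$ wherever $h\ge a/2$. Follow the profile from a maximum to the first point where $h=a/2$. At that point
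\[
\frac{a^2}{4(1+M)}\le h_x^2\le CBa .
\]
Therefore $a\le CB=Ch_\infty/\Lambda_0$, which completes the proof.
\end{proof}

\appendix
\section{Classical tools}
\subsection{Local estimates for the Stokes system}
The first lemma is Korn's inequality; see \cite[Chapter I]{OSY}. Its constant is uniform because the domains are connected unions of a bounded number of uniformly star-shaped pieces.

\begin{lemm}\label{lem:korn}
Let $\mathcal O=\{0<X<l,\ 0<Y<\hat h(X)\}$, where $N^{-1}\le l,\hat h\le N$ and $|\hat h'|\le N$. If $w\in H^1(\mathcal O;\Rr^2)$ vanishes on $Y=0$, then $\|w\|_{H^1(\mathcal O)}\le C(N)\|\Dd w\|_{L^2(\mathcal O)}$.
\end{lemm}

The second combines the regularity of weak solutions \cite{SS} with the Schauder estimates of \cite{ADN}.

\begin{lemm}\label{lem:schauder}
Let $\mathcal O$ be the unit ball of $\Rr^3$, or its part on one side of a graph through the origin with $C^{3,1/2}$ norm at most $N$. Let $w\in H^1(\mathcal O)$ be a weak solution of $-\Delta w+\na\varpi=f$, $\dv w=0$. On the graph, assume either that $w=0$ (and put $g=0$), or that $w\cdot n=0$ and $(\Dd w\,n)_{\rm tan}=g$. Then, on the part $\mathcal O'$ of $\mathcal O$ in a concentric ball of radius depending only on $N$,
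\[
\|w\|_{C^{2,1/2}(\mathcal O')}+\|\na\varpi\|_{C^{1/2}(\mathcal O')}\le C(N)\big(\|w\|_{H^1(\mathcal O)}+\|f\|_{C^{1/2}}+\|g\|_{C^{1,1/2}}\big).
\]
\end{lemm}

\subsection{Linear equations on a half-line}
The last lemma is a consequence of the roughness of exponential dichotomies \cite{Coppel}. Reversing $\tau$ gives the corresponding statement on $(-\infty,-\tau_0]$.

\begin{lemm}\label{lem:dich}
Let $\mathcal A(\tau)$ be a continuous matrix function on $[\tau_0,\infty)$. Assume that it converges to a matrix whose eigenvalues have real parts outside $[-\frac14,\frac14]$. Then the bounded solutions of $Y'=\mathcal AY$ belong to $\cX_+$. Their values at $\tau_0$ form a subspace $\mathcal N$ whose dimension is the number of stable eigenvalues. Let $Q$ be the orthogonal projection onto $\mathcal N$. For all $f\in\cX_+$ and $Y_0\in\mathcal N$, there is a unique $Y\in\cX_+$ with $Y'=\mathcal AY+f$ and $QY(\tau_0)=Y_0$, and
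\[
\|Y\|_{\cX_+}\le C\big(|Y_0|+\|f\|_{\cX_+}\big).
\]
\end{lemm}

\end{document}
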